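# Pointwise pinching, global pinching, and the sphere theorem below 1/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$ and $\delta>0$. We prove that a complete nonflat $n$-manifold with pointwise $\delta$-pinched sectional curvature is compact, and that Ricci flow deforms it to a metric with $1\le\sec\le\Lambda(n,\delta)$. We deduce that, for some $\varepsilon(n)>0$, every such manifold with $\delta=\frac14-\varepsilon(n)$ is diffeomorphic to a compact locally symmetric space of positive curvature. We also obtain diffeomorphism finiteness under pointwise pinching in even dimensions.

## 1. Introduction

Let $K_{\min}$ and $K_{\max}$ be the extreme sectional curvatures at a point. A metric is *pointwise $\delta$-pinched* if
$$0\le\delta K_{\max}\le K_{\min}$$
at every point. It is *globally $\delta$-pinched* if $\delta\le\sec\le1$ after scaling. The pointwise condition does not compare curvatures at different points, so the usual compactness theorems do not apply to it.

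We write $S$ for scalar curvature and $I$ for the curvature tensor of the unit sphere. For $n\ge4$, let $\tilde C$ be the cone of weakly PIC1 curvature tensors. It is defined by
$$R_{1313}+\lambda^2R_{1414}+R_{2323}+\lambda^2R_{2424}-2\lambda R_{1234}\ge0\tag{1.1}$$
for all orthonormal four-frames and all $\lambda\in[-1,1]$.

### Previous results

*Classification.* Brendle and Schoen [BS1, BS2] classified closed pointwise $\frac14$-pinched manifolds. Brendle [Br] proved that a closed manifold satisfying (1.1) strictly is diffeomorphic to a spherical space form.

Below $\frac14$ there are theorems of Berger [Be], Abresch–Meyer [AM] and Petersen–Tao [PTa]. The last says that a closed, simply connected, *globally* $(\frac14-\varepsilon(n))$-pinched manifold is diffeomorphic to a rank one symmetric space. Bamler, Cabezas-Rivas and Wilking [BCW] treat almost nonnegative curvature without an upper curvature bound, but they assume noncollapsing.

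*Compactness.* Following Chen–Zhu [CZ], Ni–Wu [NW], Brendle–Schoen [BS3] and Lee–Topping [LT], Deruelle, Lee, Schulze, Simon and Topping [DLSST] proved that a complete manifold with $\mathrm{Rm}-\varepsilon SI\in\tilde C$ for some small $\varepsilon>0$ is flat or compact. For $n\ge4$ this covers pointwise $\delta$-pinching only when $\delta>\frac14$. Ricci pinching suffices in dimension three (Hamilton's pinching conjecture; see [DLSST] for the history). There are also Ricci pinching theorems for Kähler manifolds [LN, Y, DJ].

### New results

**Theorem 1.** *Let $n\ge3$ and $0<\delta<1$, and let $(M^n,g)$ be complete, nonflat and pointwise $\delta$-pinched.*

*(a) $M$ is compact.*

*(b) For each $\varepsilon\in(0,\delta)$ there is a pointwise $(\delta-\varepsilon)$-pinched metric $\hat g$ on $M$ with*
$$1\le\sec_{\hat g}\le\Lambda(n,\delta,\varepsilon).$$
*It is a rescaled time slice of the Ricci flow of $g$, and it is $(1+\varepsilon)$-bi-Lipschitz to a constant multiple of $g$.*

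**Theorem 2.** *Let $n\ge4$. There are positive constants $\varepsilon(n)$ and $\varepsilon(n,\delta)$ with the following property. Suppose that $(M^n,g)$ is complete and nonflat, and that either*

*(a) $g$ is pointwise $(\frac14-\varepsilon(n))$-pinched, or*

*(b) $g$ is pointwise $\delta$-pinched and $\mathrm{Rm}+\varepsilon(n,\delta)\,SI\in\tilde C$ everywhere.*

*Then $M$ is diffeomorphic to a free isometric quotient of $S^n$, $\mathbb{CP}^{n/2}$, $\mathbb{HP}^{n/4}$ or the Cayley plane.*

**Corollary 3.** *For each even $n\ge4$ and each $\delta>0$, only finitely many diffeomorphism types of $n$-manifolds admit a complete nonflat pointwise $\delta$-pinched metric. For odd $n$ the same holds among simply connected manifolds with finite $\pi_2$.*

The corollary follows from Theorem 1(b) and the finiteness theorems for global pinching: Cheeger's in even dimensions, and [FR, PT2] in general. Our constants come from compactness arguments and are not explicit.

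### Method

Brendle's idea in [Br] is to give up scale invariance. His invariant set, defined through $M\times S^2(1)$, lies in a shifted cone $\{R:R+I\in\hat C\}$, where $\hat C$ is the weakly PIC2 cone. His pinching set is then cut out by further shifted cones. The shift absorbs errors at one curvature scale and is negligible above it. Lee and Topping [LT] used this device locally.

We apply a similar shift to the cone of $\delta$-pinched tensors, which Ricci flow does not preserve in general. The substitute for invariance is the contracted Bianchi identity, which a constant shift does not affect. It shows that, while $t|\mathrm{Rm}|$ is small, a shifted pinching condition improves the bound $|\mathrm{Rm}|\lesssim t^{-1}$ to $|\mathrm{Rm}|\lesssim t^{\alpha-1}$ with $\alpha>0$. This bound is integrable in time, and so in turn it nearly preserves the pinching.

### Conventions

Fix $n\ge3$ and $\delta\in(0,1)$. In Sections 2 and 3, constants depend only on $n$ and $\delta$ unless stated otherwise. Ricci flows are smooth but may be incomplete. We write $\Box=\partial_t-\Delta$, and $B_0,d_0$ for balls and distances at time $0$. Recall that $\Box S=2|\mathrm{Ric}|^2$. We use comparison geometry and Shi's local derivative estimates freely.

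## 2. Shifted cones and a Harnack inequality

Put
$$N=n(n-1),\qquad\theta=\frac{\delta}{2N},\qquad\beta=(n-1)\theta,\qquad\alpha=\frac{(n-2)\beta}{2(1-2\beta)}\in(0,\tfrac12).$$
Let $C_\delta$ be the convex cone of algebraic curvature tensors with $K_{\min}\ge\delta K_{\max}$. On $C_\delta$ we have $K_{\min}\ge2\theta S\ge0$ and $|R|\le CS$.

The least $s\ge0$ with $R+sI\in C_\delta$ is
$$\ell(R)=\frac{(\delta K_{\max}-K_{\min})^+}{1-\delta}.$$
This function is a maximum of linear functionals of $R$. Applying the preceding inequalities to $R+\ell I$ gives, for every $R$,
$$K_{\min}+\ell\ge2\theta S^+,\qquad|R|\le C\big(S+(N+1)\ell\big).\tag{2.1}$$

For a constant $\sigma>0$, consider the condition
$$K_{\min}\ge\theta S^+-\sigma.\tag{$P_\sigma$}$$
Let $u=S+2N\sigma$ be the scalar curvature of $R+2\sigma I$. Under $(P_\sigma)$, the sectional curvatures of $R+2\sigma I$ are at least $\theta S^++\sigma\ge\theta u$. Hence
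$$u\ge N\sigma,\qquad|R|\le Cu,\qquad\mathrm{Ric}+2(n-1)\sigma g\ge\beta ug.\tag{2.2}$$

**Lemma 2.1.** *There is $A\ge4$ with the following property. Let $g(t)$, $t\in[A^{-1},1]$, be a Ricci flow on $U$ with $B_{g(1)}(x,A)\Subset U$. Suppose that $|\mathrm{Rm}|\le A^{-4}$ and that $(P_\sigma)$ holds everywhere, for some constant $\sigma>0$. Then*
$$u(x,\tfrac12)\le2^{1-\alpha}u(x,1).$$

*Proof.* Suppose there are counterexamples $(g_i,x_i,\sigma_i)$ with $A_i\to\infty$. Pull them back by the exponential map of $g_i(1)$ at $x_i$. By Shi's estimates, the pulled-back flows converge smoothly on compact subsets of $\mathbb R^n\times(0,1]$ to the static Euclidean metric.

Put $v_i=u_i/u_i(0,1)>0$. By (2.2),
$$\Box v_i=V_iv_i,\qquad0\le V_i=2|\mathrm{Ric}|^2/u_i\le CA_i^{-4}.$$
The parabolic Harnack inequality bounds $v_i$ on compact subsets of $\mathbb R^n\times(0,1)$. A subsequence therefore converges locally uniformly there to a nonnegative solution $v$ of the heat equation, with
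$$v(0,\tfrac12)\ge2^{1-\alpha}.\tag{2.3}$$

Fix $s\in(0,\frac12)$, and set
$$\Gamma_\tau(y)=(4\pi\tau)^{-n/2}e^{-|y|^2/4\tau},\qquad F(\tau)=\int v(y,s)\Gamma_\tau(y)\,dy.$$
Compare the supersolutions $v_i$ with Dirichlet solutions of the heat equation on a large ball, starting at time $s$. Letting first $i$ and then the radius tend to infinity gives $F(1-s)\le1$. Since $\tau^{n/2}\Gamma_\tau$ increases with $\tau$, the function $F$ is finite and continuous on $(0,1-s]$, and smooth in the interior. Widder's representation theorem for nonnegative solutions gives $F(\frac12-s)=v(0,\frac12)$.

At time $s$, the tensors
$$P_i=\frac{\mathrm{Ric}_{g_i}+2(n-1)\sigma_ig_i}{u_i(0,1)}$$
satisfy $\operatorname{tr}P_i=v_i$ and $P_i\ge\beta v_ig_i$. The Bianchi identity gives $\operatorname{div}P_i=\frac12dv_i$. The $P_i$ are locally bounded, so a subsequence has a weak-$*$ limit $P$ with
$$\operatorname{tr}P=v,\qquad P\ge\beta v\,\mathrm{Id},\qquad\operatorname{div}P=\tfrac12dv\quad\text{in distributions}.$$
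For $\tau<1-s$, the function $v(\cdot,s)\Gamma_\tau$ is integrable against every polynomial. We may therefore integrate by parts:
$$\int\langle P,\nabla^2\Gamma_\tau\rangle=\frac12\int v\,\Delta\Gamma_\tau=\frac12F'(\tau).$$
The matrix
$$H=\nabla^2\Gamma_\tau+\frac{\Gamma_\tau}{2\tau}\mathrm{Id}=\frac{\Gamma_\tau}{4\tau^2}\,y\otimes y$$
is nonnegative. Consequently
$$\frac{F'}2+\frac F{2\tau}=\int\langle P,H\rangle\ge\beta\int v\operatorname{tr}H=\beta\Big(F'+\frac{nF}{2\tau}\Big).$$
Equivalently,
$$\tau F'\ge-\frac{1-n\beta}{1-2\beta}F=-(1-2\alpha)F.$$
So $\tau^{1-2\alpha}F$ is nondecreasing, and
$$(\tfrac12-s)^{1-2\alpha}\,v(0,\tfrac12)\le(1-s)^{1-2\alpha}.$$
Letting $s\to0$ gives $v(0,\frac12)\le2^{1-2\alpha}$, contradicting (2.3). ∎

## 3. Persistence of pinching

We use the following special case of the local maximum principle of Lee and Tam [LTa, Theorem 1.1], in rescaled form.

**Local maximum principle.** *Let $g(t)$, $t\in[0,T]$, be a Ricci flow on $U$ with $B_0(x,\rho)\Subset U$. On this ball, suppose that $|\mathrm{Rm}|\le c/t$ and that $w$ is continuous, with $w\le c/t$ and $w(\cdot,0)\le0$. Suppose also that $\Box w\le0$ in the barrier sense wherever $w>0$. Then for each $m\ge1$,*
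$$w(x,t)\le t^m\rho^{-2m-2}\qquad\text{for }t\le\min\{T,\tau(n,c,m)\rho^2\}.$$

In the next two statements, $g(t)$, $t\in[0,T]$, is a Ricci flow on $U$, with $B_0(x,\rho)\Subset U$ and with $g(0)$ pointwise $\delta$-pinched. The curvature bounds are assumed on $B_0(x,\rho)$.

**Lemma 3.1.** *There are $\tau_1,C>0$ such that, if $t|\mathrm{Rm}|\le\mu(t/T)^\alpha$ with $\mu\le1$ and $T\le\tau_1\rho^2$, then at $x$*
$$\ell\le C\mu S^++t^2\rho^{-6}.$$

*Proof.* Let $k(t)=\mu T^{-\alpha}t^{\alpha-1}$ and $a=N+1$. In an evolving orthonormal frame, $\Box\mathrm{Rm}$ is quadratic in $\mathrm{Rm}$. Extending a maximizing linear functional by parallel transport gives a lower barrier for $\ell$. By (2.1) there is a constant $L$ such that, in the barrier sense,
$$\Box\ell\le C|\mathrm{Rm}|^2\le Lk\,(S+a\ell).$$
Let $\varphi(t)$ solve $\varphi'=Lk(1+a\varphi)$ with $\varphi(0)=0$. Since $\int_0^Tk=\mu/\alpha$, we have $0\le\varphi\le C\mu$. Since $\Box S\ge0$,
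$$\Box(\ell-\varphi S)\le Lak\,(\ell-\varphi S).$$
Apply the local maximum principle with $m=2$ to $w=e^{-La\int_0^tk}(\ell-\varphi S)$. ∎

**Proposition 3.2.** *There are $\eta_0,\tau_0\in(0,1)$ and $C$ with the following property. If $|\mathrm{Rm}|\le\eta/t$ with $\eta\le\eta_0$, and $T\le\tau_0\rho^2$, then at $x$, for all $t\in[0,T]$,*
$$t|\mathrm{Rm}|\le C(\eta+T\rho^{-2})(t/T)^\alpha,\qquad K_{\min}\ge\theta S^+-\rho^{-2},\qquad\tfrac14g(0)\le g(t)\le4g(0).$$

*Proof.* Scale so that $\rho=1$, and take $\eta_0\le A^{-5}$. Put
$$t_j=2^{-j}T,\qquad r_j=\tfrac14+\sum_{i=1}^j\big(3At_i^{1/2}+2t_i^{1/4}\big).$$
For small $\tau_0$ we have $r_j\le\frac12$ for all $j$, and $3A\sqrt T<\frac14$. Consider the statement

$(H_j)$: on $B_0(x,r_j)\times[0,t_j]$, condition $(P_1)$ holds and $\frac14g(0)\le g(t)\le4g(0)$.

Because of the shift, $(P_1)$ is strict at time $0$. Thus $(H_j)$ holds for all large $j$. We argue by downward induction.

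Assume $(H_j)$, and let $y\in B_0(x,r_j-3A\sqrt{t_j})$ and $0<t\le t_j$. Lemma 2.1 applies at $y$ to the flow rescaled by $1/t$. With $u=S+2N$, it gives
$$\tfrac t2\,u(y,\tfrac t2)\le2^{-\alpha}\,t\,u(y,t).$$
On $[t_j/2,t_j]$ we have $tu\le C(\eta+t_j)$. Iterating and using (2.2), we obtain
$$t|\mathrm{Rm}|(y,t)\le C(\eta+t_j)(t/t_j)^\alpha\qquad\text{for }t\le\min\{2t_j,T\}.\tag{3.1}$$
For $t\ge t_j$ this follows directly from $t|\mathrm{Rm}|\le\eta$. The constant $C$ is independent of $j$.

Suppose $j\ge1$. For small $\eta_0$ and $\tau_0$, Lemma 3.1 applies on $[0,2t_j]$ to the ball of radius $t_j^{1/4}$ about any point of $B_0(x,r_{j-1})$. It gives
$$\ell\le C(\eta_0+\tau_0)S^++4t_j^{1/2}\le\theta S^++1.$$
By (2.1), this implies $(P_1)$. Integrating (3.1) gives $\int_0^{2t_j}|\mathrm{Rm}|\,dt\le C(\eta_0+\tau_0)$, and hence the metric bounds. So $(H_{j-1})$ holds.

The proposition follows from $(H_0)$ and from (3.1) with $j=0$. ∎

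## 4. Average curvature at infinity

In Sections 4 and 5 we assume that $(M,g)$ is complete, noncompact, nonflat and pointwise $\delta$-pinched, and we derive a contradiction. Constants may now depend on $(M,g)$. Fix $p\in M$ and put $r=d(p,\cdot)$. We write $|E|$ for the volume of a set $E$.

At some point all sectional curvatures are positive. So $M$ contains no line, and $M$ is diffeomorphic to $\mathbb R^n$ by Perelman's theorem [P1].

As $R\to\infty$, the spaces $(M,R^{-2}g,p)$ converge to a Euclidean cone. Its cross-section is the space of rays from $p$ with the pseudometric $\angle_\infty$, the limit of comparison angles. Two rays with $\angle_\infty=\pi$ would form a line. Hence $\angle_\infty<\pi$ always, and **the cone contains no line**.

The next lemma uses the positivity of the Einstein tensor, which was exploited locally in [GLZ]. The transport argument is modeled on Serre's [Se].

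**Lemma 4.1.** *For every ball $B\subset M$ and every measurable $E\subset B$,*
$$\int_{2B}S\le C\int_BS,\qquad\int_ES\le C\Big(\frac{|E|}{|B|}\Big)^{1/n}\int_BS,$$
*where $C=C(n,\delta)$.*

*Proof.* Scale so that $B$ has radius $1$, and let $d$ be the distance from its center. The tensor $G=\frac12Sg-\mathrm{Ric}$ is divergence free. In an orthonormal basis, $G(e_1,e_1)=\sum_{2\le i<j}K(e_i,e_j)$. Since $n\ge3$, it follows that $cSg\le G\le Sg$.

We have $\nabla^2d^2\le2g$ in distributions. For $\phi=(9-d^2)_+^k$ with $k>2$, this gives
$$0=\int\langle G,\nabla^2\phi\rangle\ge k\int(9-d^2)_+^{k-2}\big(4c(k-1)d^2-9n\big)S.$$
Choose $k$ with $4c(k-1)\ge9n+1$. The last bracket is then at least $1$ outside $B$, and the first inequality follows.

For the second, assume $|E|>0$. Let $\Psi=\exp(-\nabla\psi)$ be the optimal transport map, for the cost $d^2/2$, from normalized volume on $E$ to normalized volume on $B$. The potential $\psi$ is an infimum of functions $\frac12d(\cdot,y)^2+\text{const}$ with $y\in\bar B$. Thus $g-\nabla^2\psi$ is a nonnegative tensor-valued measure, and $|\nabla\psi|\le3$ on $2B$.

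The Jacobian equation [CMS, Section 4] says that, almost everywhere on $E$,
$$|B|/|E|=\det Y\,\det(H-\nabla^2\psi),\qquad H-\nabla^2\psi\ge0.$$
Here $Y$ is the differential of $\exp_x$ at $-\nabla\psi(x)$, and $H$ is the Hessian of $\frac12d(\cdot,\Psi(x))^2$. In this formula $\nabla^2\psi$ denotes the absolutely continuous part of the Hessian.

Since $\sec\ge0$, we have $\det Y\le1$ and $H\le g$. Hence $\operatorname{tr}(g-\nabla^2\psi)\ge n(|B|/|E|)^{1/n}$ almost everywhere on $E$. Take a cutoff $\zeta$ supported in $2B$, with $\zeta=1$ on $B$ and $|\nabla\zeta|\le2$. Then
$$cn\Big(\frac{|B|}{|E|}\Big)^{1/n}\int_ES\le\int\zeta\langle G,g-\nabla^2\psi\rangle=\int\big(\zeta\operatorname{tr}G+G(\nabla\zeta,\nabla\psi)\big)\le C\int_{2B}S.$$
Now apply the first inequality. ∎

**Lemma 4.2.** *If there are rays $\gamma,\gamma_1$ from $p$ with $\angle_\infty(\gamma,\gamma_1)>0$, then*
$$\lim_{R\to\infty}\frac{R^2}{|B(p,R)|}\int_{B(p,R)}S=0.$$

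*Proof.* Let $b=\lim_{t\to\infty}(t-d(\cdot,\gamma(t)))$. This function is convex and $1$-Lipschitz, with $b(p)=0$. Moreover,
$$b(\gamma_1(s))/s\to\cos\angle_\infty(\gamma,\gamma_1)\in(-1,1).$$

*Step 1: three properties of $b$.* At each point $x$ where $b$ is differentiable, $\Phi_t(x)=\exp_x(t\nabla b)$ is a ray along which $b$ increases with unit speed. Its velocity is a subgradient of $b$. Convexity and the first variation formula therefore give
$$d(\Phi_tx,\Phi_ty)\ge d(x,y).\tag{4.1}$$

Put $q(x)=\int_0^\infty K_{\min}(\Phi_tx)\,dt$. The function $b(x)+L-d(\cdot,\Phi_Lx)$ supports $b$ from below at $x$. Apply the second variation formula with $(1-t/L)$ times a parallel field, and let $L\to\infty$. For a unit speed geodesic $c$ and $f=b\circ c$, this gives
$$f''(s)\ge\big(1-f'(s)^2\big)\,q(c(s)),\tag{4.2}$$
provided $f$ is twice differentiable at $s$ and $b$ is differentiable at $c(s)$.

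Finally, for minimizing unit speed segments $c:[0,l]\to M$ from $p$,
$$0\le\frac{b(c(l))}l-\frac{b(c(s))}s\to0\qquad\text{as }s\to\infty,\text{ uniformly in }c\text{ and }l\ge s.\tag{4.3}$$
Indeed, $b(c(s))/s$ is nondecreasing by convexity. Given $c_i$ and $l_i\ge s_i\to\infty$, pass to a limit ray $c_\infty$ and put $a=\lim b(c_\infty(s))/s$. Monotonicity gives $\liminf b(c_i(s_i))/s_i\ge a$. Hinge comparison gives $d(c_i(l_i),c_\infty(l_i))=o(l_i)$, so $b(c_i(l_i))/l_i\to a$. This proves (4.3).

*Step 2: $q$ is small on most of a ball.* Work in the metric $R^{-2}g$, with $b,r,q,\Phi$ defined for that metric. Let $z$ be the point of $\gamma_1$ with $r(z)=1$. There are fixed $\nu\in(0,\frac14)$ and $a_1<1$ such that $|b|\le a_1r$ on $B=B(z,\nu)$ for all large $R$. Fix a small $\epsilon>0$. Below, $C$ is independent of $R$ and $\epsilon$, and $o(1)$ refers to $R\to\infty$.

For a unit vector $v\in T_pM$, let $l(v)$ be the minimum of $2$ and the cut distance. Let $J(s,v)$ be the polar volume density. By Bishop–Gromov,
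$$J(s,v)\le CJ(\tfrac12,v)\quad\text{for }\tfrac12\le s<l(v),\qquad\int_{\{l(v)>1/2\}}J(\tfrac12,v)\,dv\le C|B|.\tag{4.4}$$
Thus the points $\exp(sv)\in B$ with $l(v)-\epsilon<s\le l(v)$ form a set $Z$ with $|Z|\le C\epsilon|B|$.

Suppose the segment in direction $v$ meets $B$, and put $f(s)=b(\exp sv)$ and $l=l(v)$. On $[\frac12,l-\epsilon]$, the derivative $f'$ lies between $2f(\frac12)$ and $(f(l)-f(l-\epsilon))/\epsilon$. By (4.3), both numbers equal $f(l)/l+o(1)$, and $|f(l)/l|\le a_1+o(1)$.

Integrating (4.2) therefore gives
$$\int_{1/2}^{l-\epsilon}q(\exp sv)\,ds=o(1),$$
uniformly for almost all such $v$. By (4.4), $\int_{B\setminus Z}q=o(1)|B|$. Hence, for large $R$, the set $X=\{x\in B:q(x)\le\epsilon^3\}$ satisfies $|X|\ge(1-C\epsilon)|B|$.

*Step 3: $S$ is small on average.* For $x\in X$, the times $t\in[0,\epsilon]$ with $K_{\min}(\Phi_tx)>\epsilon$ have measure at most $\epsilon^2$. By Fubini there are $t\in[0,\epsilon]$ and $X'\subset X$ such that $|X'|\ge(1-\epsilon)|X|$ and $K_{\min}\le\epsilon$ on $\Phi_t(X')$.

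By (4.1), $|\Phi_t(X')|\ge|X'|$. Also $\Phi_t(X')\subset B(z,\nu+\epsilon)$, and this ball has volume at most $(1+C\epsilon)|B|$. So $S\le C\epsilon$ on $B\setminus E$ for some set $E$ with $|E|\le C\epsilon|B|$.

For small $\epsilon$, Lemma 4.1 gives $\int_ES\le\frac12\int_BS$. Therefore $\int_BS\le C\epsilon|B|$. The doubling inequality of Lemma 4.1 and volume doubling now give $\int_{B(p,1)}S\le C\epsilon|B(p,1)|$ for all large $R$. Since $\epsilon$ is arbitrary, the lemma follows. ∎

## 5. Proof of Theorem 1(a)

### 5.1 Improving the curvature bound

Call $x$ *$\epsilon$-straight at scale $s$* if there are points $y_\pm$ with
$$d_0(x,y_\pm)=s,\qquad d_0(y_+,y_-)\ge(2-\epsilon)s.$$

**Lemma 5.1.** *For each $\eta'>0$ there is $\epsilon\in(0,\tau_0)$ with the following property. In the setting of Proposition 3.2, suppose that $|\mathrm{Rm}|\le\eta_0/t$, that $T\le\epsilon\rho^2$, and that $x$ is $\epsilon$-straight at all scales $s\le\rho/4$. Then $|\mathrm{Rm}|(x,T)\le\eta'/T$.*

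*Proof.* Suppose there are counterexamples with $\epsilon_i\to0$. Scale them so that $T=1$; then $\rho_i\to\infty$. By Proposition 3.2, on $B_0(x_i,\rho_i/2)$ the metrics $g_i(t)$ are uniformly equivalent and
$$K_{\min}\ge\theta S^+-4\rho_i^{-2}.\tag{5.1}$$
This bound and the Hamilton–Perelman distance estimate [P2, Lemma 8.3] give
$$d_0-C\le d_{g_i(1)}\le(1+o(1))d_0$$
on balls of fixed radius about $x_i$.

A subsequence of the time-one metrics, based at $x_i$, converges to a complete Alexandrov space $(X,x_\infty)$ of nonnegative curvature. For every $s$, the space $X$ contains points $y_\pm$ with $d(x_\infty,y_\pm)\le s$ and $d(y_+,y_-)\ge2s-C$. Their comparison angle at $x_\infty$ tends to $\pi$ as $s\to\infty$. So there is a line through $x_\infty$.

By the splitting theorem, each segment of this line is the unique minimizer between its endpoints. For each $L$ we can therefore find minimizing $g_i(1)$-geodesics of length $2L+o(1)$ whose midpoints are at distance $o(1)$ from $x_i$.

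We assumed $|\mathrm{Rm}|(x_i,1)>\eta'$. By (2.2), (5.1) and Shi's estimate, for large $i$ we have $\mathrm{Ric}\ge c$ on $B_{g_i(1)}(x_i,c)$, with $c>0$ independent of $i$ and $L$. Elsewhere along the geodesics, $\mathrm{Ric}\ge-o(1)$. The second variation formula with a piecewise linear test function gives $c^2/4\le2(n-1)/L$ for large $L$. This is a contradiction. ∎

### 5.2 A Ricci flow on the end

Let $x_i\to\infty$ in $M$. Segments $px_i$ subconverge to a ray $\gamma$, and hinge comparison gives $d(x_i,\gamma(r(x_i)))=o(r(x_i))$. The comparison angle at $x_i$ between $p$ and $\gamma(2r(x_i))$ therefore tends to $\pi$. This has two consequences.

First, $r$ has no critical points outside a compact set, so the end of $M$ is topologically a product over the values of $r$. Since $M\cong\mathbb R^n$ and $n\ge3$, the end is connected and simply connected. So are the annuli
$$\mathcal A_k=\{R/k<r<kR\},$$
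for fixed $k>1$ and large $R$.

Second, for each $\epsilon>0$ there is $c_\epsilon\in(0,1)$ such that every $x\in M$ is $\epsilon$-straight at all scales $s\le c_\epsilon(1+r(x))$. For distant points this follows from monotonicity of comparison angles. On a compact set it follows from the positive injectivity radius.

**Lemma 5.2.** *For some $\kappa>0$ there is a Ricci flow with $g(0)=g$ and $|\mathrm{Rm}|\le\eta_0/t$ on*
$$\{(x,t):0\le t<\kappa(1+r(x))^2\}.$$

*Proof.* We use the extension scheme of Hochard [Ho] and Simon–Topping [ST]. Its input is the following consequence of Hochard's conformal completion and Shi's existence theorem.

> If $(V,h)$ is possibly incomplete and $|\mathrm{Rm}_h|\le\lambda^{-2}$, then there is a Ricci flow starting from $h$ on $\{x:B_h(x,\lambda)\Subset V\}\times[0,a_n\lambda^2]$, with $|\mathrm{Rm}|\le\Lambda_n\lambda^{-2}$.

Put $\eta'=\min\{a_n/3,\eta_0/(4\Lambda_n)\}$ and take $\epsilon$ from Lemma 5.1. For $i\in\mathbb N$ define
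$$D=\epsilon^{-1/2}+2(\eta')^{-1/2},\qquad\varrho=\min\{c_\epsilon(1+r),(i-r)^+\},\qquad\Omega_j=\{\varrho>2^jD\}.$$
The function $\varrho$ is $1$-Lipschitz and compactly supported. We construct compatible flows on $\Omega_j\times[0,4^j]$ with $|\mathrm{Rm}|\le\eta_0/t$, by induction on $j\in\mathbb Z$. For very negative $j$, the quoted result provides such a flow.

Given the flow on $\Omega_j\times[0,4^j]$, let $V=\{\varrho>2^j(D+\epsilon^{-1/2})\}$. Apply Lemma 5.1 and Proposition 3.2 with $\rho=2^j\epsilon^{-1/2}$. On $V$ they give
$$|\mathrm{Rm}_{g(4^j)}|\le\eta'4^{-j},\qquad g(4^j)\ge\tfrac14g.$$
Put $\lambda=2^j(\eta')^{-1/2}$. For $x\in\Omega_{j+1}$ we have $B_{g(4^j)}(x,\lambda)\subset B_0(x,2\lambda)\Subset V$. So the flow extends on $\Omega_{j+1}$ for an additional time $3\cdot4^j$, during which $|\mathrm{Rm}|\le\eta_04^{-j-1}$. This completes the induction.

The resulting flow is defined wherever $\varrho(x)>0$ and $t\le\varrho(x)^2/(4D^2)$. Chen's local curvature estimate [Ch] (see also [ST]) and Shi's estimates give local smooth bounds up to $t=0$, uniformly in $i$. Take a subsequential limit as $i\to\infty$, with $\kappa=c_\epsilon^2/(4D^2)$. ∎

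Put $g_R(t)=R^{-2}g(R^2t)$. By Proposition 3.2 there is $t_*>0$, independent of $R$, such that
$$|\mathrm{Rm}_{g_R(t)}|\le Ct^{\alpha-1},\qquad e^{-Ct^\alpha}g_R(0)\le g_R(t)\le e^{Ct^\alpha}g_R(0)\tag{5.2}$$
on $\mathcal A_{10}\times(0,t_*]$.

### 5.3 The asymptotic cone is not a half-line

Suppose it is. By (5.2), the manifolds $(\mathcal A_{10},g_R(t_*))$ have uniformly bounded curvature, and along a sequence $R\to\infty$ they collapse to an interval.

Apply Fukaya's fibration theorem in its local form [F; CFG, §2]. For large $R$ it gives an open set $V$, with $\mathcal A_4\subset V\subset\mathcal A_9$, that fibers over an interval. The fibers are closed infranilmanifolds of dimension $n-1$ whose diameters tend to zero.

A fiber $F$ through a point with $r=R$ satisfies $F\subset\mathcal A_2\subset V$. The inclusion $F\subset V$ is a homotopy equivalence and $\mathcal A_2$ is simply connected, so $\pi_1(F)$ is trivial. But an infranilmanifold of positive dimension has infinite fundamental group. This is a contradiction.

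Thus Lemma 4.2 applies.

### 5.4 Smoothing to an asymptotically flat metric

We work with $g_R(t)$. Let $\mathcal V$ be the $g_R(0)$-volume of $\{r<10R\}$. Choose a smooth domain $W$ with $\mathcal A_9\subset W\Subset\mathcal A_{10}$, and a cutoff $\chi$ supported in $\mathcal A_9$ and equal to $1$ on $\mathcal A_8$.

Let $v\ge0$ solve $\Box v=0$ on $W$, with zero boundary values and $v(\cdot,0)=C\chi S$. Choose $C$ so that $v(\cdot,0)\ge|\mathrm{Rm}|$ on $\mathcal A_8$. By (5.2), $\frac d{dt}\int_Wv\le Ct^{\alpha-1}\int_Wv$. Lemma 4.2 then gives $\int_Wv=o(1)\mathcal V$ as $R\to\infty$, uniformly in $t\le t_*$.

Where $\mathrm{Rm}\ne0$, we have $\Box|\mathrm{Rm}|\le Ct^{\alpha-1}|\mathrm{Rm}|$. Apply the local maximum principle to $e^{-C't^\alpha}|\mathrm{Rm}|-v$, with $C'$ large and $m=4n+2$. For some fixed small $t_1>0$, it gives $|\mathrm{Rm}|\le C(v+t^m)$ on $\mathcal A_7\times[0,t_1]$. Hence
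$$\mathcal V^{-1}\int_{\mathcal A_7}|\mathrm{Rm}|(\cdot,t)\le o(1)+Ct^m.\tag{5.3}$$

Let $x\in\mathcal A_6$ and $h=|\mathrm{Rm}|(x,t)$. Since $|\nabla\mathrm{Rm}|\le Ct^{-3/2}$, we have $|\mathrm{Rm}|\ge h/2$ on the ball of radius $cht^{3/2}$ about $x$. This ball lies in $\mathcal A_7$. By (5.2) and Bishop–Gromov for $g$, its volume is at least $c(ht^{3/2})^n\mathcal V$. Thus (5.3) gives
$$h^{n+1}t^{3n/2}\le o(1)+Ct^m.$$
Since $m-\frac{3n}2\ge2(n+1)$, there is a positive function $\omega(R)\to0$ such that $|\mathrm{Rm}|\le Ct^2$ on $\mathcal A_6\times[\omega(R),t_1]$. By Shi's estimates,
$$|\nabla^k\mathrm{Rm}|\le Ct^{2-k/2}\qquad\text{on }\mathcal A_5\times[2\omega(R),t_1],\quad k=0,1,2.\tag{5.4}$$

Choose $s_j\to0$ with $s_j\ge2\omega(2^j)$ and $s_j/2\le s_{j+1}\le s_j$. Put $T_j=4^js_j$. For large $j$, define
$$\tilde g=(1-\chi_j)\,g(T_j)+\chi_j\,g(T_{j+1})\qquad\text{on }\{2^j\le r\le2^{j+1}\},$$
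where the cutoff $\chi_j$ equals $0$ near the inner boundary and $1$ near the outer boundary.

With $R=2^j$, we can take $\chi_j$ uniformly bounded in $C^2$ with respect to $g_R(s_j)$. To do so, mollify $r/R$ at a small fixed scale using the exponential map of that metric, and compose with a fixed cutoff. The estimates for this mollification use only (5.4), and no injectivity radius bound. Extend $\tilde g$ to a smooth metric over the remaining compact region.

After scaling by $R^{-2}$, the two interpolated metrics are $g_R(s_j)$ and $g_R(4s_{j+1})$, where $2s_j\le4s_{j+1}\le4s_j$. By (5.4), their curvatures tend to zero. Integrating (5.4) in time shows that their difference tends to zero in $C^2$ with respect to $g_R(s_j)$. Together with (5.2), this gives
$$r^2|\mathrm{Rm}_{\tilde g}|\to0,\qquad|\tilde g-g|_g\to0\qquad\text{as }r\to\infty.$$
In particular, $\tilde g$ is complete and has the same asymptotic cone as $g$.

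We now use a theorem of Petrunin and Tuschmann [PT1, Theorem A].

> Suppose a complete noncompact $n$-manifold satisfies $r^2|\mathrm{Rm}|\to0$, and its rescalings converge to a metric cone. Then the cone of each simply connected end is $\mathbb R^n$, or else $n=4$ and the cone is $\mathbb R^3$ or $\mathbb R\times[0,\infty)$.

The only end of $M$ is simply connected. Each of these cones contains a line, whereas the asymptotic cone of $g$ does not. This contradiction proves Theorem 1(a). ∎

## 6. Proof of Theorem 1(b)

Now $M$ is closed. Since $S\ge0$ and $S\not\equiv0$, the Ricci flow has $S>0$ for $t>0$, and its curvature blows up in finite time.

Fix a small $\eta\in(0,\eta_0]$. There is a first time at which $\max_Mt|\mathrm{Rm}|=\eta$. Rescale so that this time is $1$, and choose $p$ with $|\mathrm{Rm}|(p,1)=\eta$. For small $\eta$, the flow continues to time $2$, with $|\mathrm{Rm}|\le2\eta$ on $[1,2]$.

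Apply Proposition 3.2 and Lemma 3.1 on $[0,1]$, and let $\rho\to\infty$. With $C=C(n,\delta)$ we obtain
$$|\mathrm{Rm}|\le C\eta\,t^{\alpha-1}\quad\text{on }(0,2],\qquad\ell\le C\eta S\quad\text{on }[0,1].\tag{6.1}$$
Thus $g(1)$ is $e^{C\eta}$-bi-Lipschitz to $g(0)$ and is pointwise $(\delta-C\eta)$-pinched. Take $\eta$ small enough that $C\eta\le\delta/2$ and that the two requirements involving $\varepsilon$ hold. It remains to prove
$$\sec_{g(1)}\ge c(n,\delta,\eta)>0.\tag{6.2}$$

By Shi's estimates, $S(p,1-c)\ge c\eta$ for some $c>0$. The equation $\Box S=(2|\mathrm{Ric}|^2/S)S$ has bounded potential on $[\frac12,1]$. A chain of parabolic Harnack inequalities, applied after pulling back by exponential maps, gives a lower bound for $S(\cdot,1)$ at bounded distance from $p$. By pinching,
$$\sec_{g(1)}\ge c(n,\delta,\eta,D)>0\quad\text{on }B_{g(1)}(p,D+1),\qquad\text{for every }D.\tag{6.3}$$
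So it suffices to bound the diameter of $g(1)$ in terms of $n,\delta,\eta$.

Suppose instead that a sequence $(M_i,g_i(1),p_i)$ has diameters tending to infinity. We claim that $\operatorname{inj}(p_i)\ge\frac12$ for large $i$ along a subsequence. The argument follows Gromoll–Meyer and Hamilton; compare [CKL].

Pass to a pointed Gromov–Hausdorff limit $(X,p_\infty)$, which is a noncompact Alexandrov space of nonnegative curvature. By the comparison argument at the start of Section 5.2, there is $D\ge4$ such that every point at distance $D$ from $p_\infty$ lies within $D/2$ of $\gamma(D)$ for some ray $\gamma$ from $p_\infty$. For a large fixed $L$, define
$$b_i(x)=\max\{d(p_i,q)-d(x,q):d(p_i,q)\ge L\}.$$
Then $b_i$ is $1$-Lipschitz and $b_i(p_i)=0$. Taking $q$ close to $\gamma(L+1)$ shows that, for large $i$, $b_i\ge1$ on the sphere of radius $D$ about $p_i$.

Let $x\in B(p_i,D)$, and let $q$ attain the maximum at $x$. By (6.3) and the second variation formula, $d(\cdot,q)$ has an upper support function at $x$ whose Hessian annihilates the radial direction and is at most $(L-D)^{-1}-c/4$ in orthogonal directions. Choose $L$ so large that this number is negative. Then $e^{b_i}$ is strictly convex along geodesics in $B(p_i,D)$.

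Suppose $\operatorname{inj}(p_i)<\frac12$. Let $x$ minimize $b_i$ on the compact set
$$\{y\in\bar B(p_i,D):\operatorname{inj}(y)\le\operatorname{inj}(p_i)\}.$$
Then $b_i(x)\le0$, so $B(x,1)\subset B(p_i,D)$. Since $\sec\le1$, there is a geodesic loop at $x$ of length $2\operatorname{inj}(x)<1$. Its midpoint $y$ satisfies $\operatorname{inj}(y)\le\operatorname{inj}(x)$, and strict convexity gives $b_i(y)<b_i(x)$. This contradicts the choice of $x$ and proves the claim.

By the claim and Shi's estimates, a subsequence converges smoothly to a complete, noncompact, nonflat, pointwise $\frac\delta2$-pinched manifold. This contradicts Theorem 1(a). Hence (6.2) holds, and a rescaling of $g(1)$ is the required metric. ∎

## 7. Proof of Theorem 2

**Part (a) follows from part (b).** Let $R$ be $(\frac14-\varepsilon)$-pinched, with $\varepsilon\le\frac1{20}$. Then $R\in C_{1/5}$, and
$$R+\tfrac43\varepsilon K_{\max}I\in C_{1/4}.$$
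Berger's inequality $|R_{1234}|\le\frac23(K_{\max}-K_{\min})$ gives $C_{1/4}\subset\tilde C$. Since $\frac43K_{\max}\le\frac{20}{3N}S\le S$, we conclude that $R+\varepsilon SI\in\tilde C$.

**Part (b).** With Section 6 available, we can use a limiting argument like that of [PTa]. Suppose $(M_i,g_i)$ are counterexamples with $\delta$ fixed and $\varepsilon_i\to0$. They are closed by Theorem 1(a). Normalize their Ricci flows as in Section 6, with one fixed $\eta$.

The cone $\tilde C$ is convex and invariant under Hamilton's ODE [BS1, Br]. Hence $f=\operatorname{dist}(\mathrm{Rm},\tilde C)$ satisfies $\Box f\le C|\mathrm{Rm}|f$ in the barrier sense where it is positive; see [LT, Section 3]. Initially $f\le C\varepsilon_iS$. The bound (6.1) is integrable in time and $\Box S\ge0$, so the maximum principle gives
$$f\le C\varepsilon_iS\qquad\text{on }M_i\times[0,2].\tag{7.1}$$

The manifold $M_i$ is not diffeomorphic to a spherical space form. By Brendle's theorem [Br], there are a point $x_i$, a four-frame and a value of $\lambda$ for which the left side of (1.1) is nonpositive for $g_i(1)$.

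We take a smooth subsequential limit $(Y,h(t),x)$, $t\in(\frac12,2)$, as follows.

- If $n$ is even, the theorems of Synge and Klingenberg bound the injectivity radius of $g_i(1)$ from below, and (6.2) bounds its diameter. We take a global limit. Then $Y$ is closed and diffeomorphic to $M_i$ for large $i$.
- If $n$ is odd, we pull back to a fixed small ball in $T_{x_i}M_i$ by the exponential map of $g_i(1)$, and take a limit on that ball.

By (7.1), the curvature of $h(t)$ lies in $\tilde C$. By (6.2), $\sec_{h(1)}>0$. At $(x,1)$, equality holds in (1.1) for some frame and some $\lambda$.

By the strong maximum principle of Brendle and Schoen [BS2], this equality is preserved under parallel transport of the frame. We use the version in [W, Appendix], which does not require completeness.

Suppose the restricted holonomy group of $h(1)$ were $SO(n)$. Then equality would also hold after permuting $e_1,e_2,e_3$ cyclically. Add the three equalities. The terms $R_{1234}$, $R_{2314}$ and $R_{3124}$ cancel by the first Bianchi identity. What remains is positive because $\sec>0$, a contradiction.

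So the restricted holonomy group is not $SO(n)$. Positive curvature makes $h(1)$ locally irreducible and not Ricci-flat. By Berger's holonomy theorem, which is local, $h(1)$ is locally symmetric or has restricted holonomy $U(n/2)$ or $Sp(n/4)Sp(1)$, with $n\ge8$ in the last case.

An odd-dimensional locally symmetric space of positive curvature has constant curvature, and hence restricted holonomy $SO(n)$. Therefore $n$ is even, and $Y\cong M_i$ is closed. Three cases remain.

1. If $h(1)$ is locally symmetric, then it has rank one, because $\sec>0$.

2. If the restricted holonomy is $Sp(n/4)Sp(1)$, the universal cover is a closed quaternion-Kähler manifold of positive sectional curvature. By a theorem of Berger it is isometric to $\mathbb{HP}^{n/4}$ up to scale [Bes, Chapter 14].

3. If the restricted holonomy is $U(n/2)$, the universal cover is a closed Kähler manifold of positive curvature. It is biholomorphic to $\mathbb{CP}^{n/2}$ by the theorem of Mori and Siu–Yau [SY]. By Synge's theorem, $|\pi_1(Y)|\le2$. A nontrivial deck transformation sends the parallel complex structure $J$ to $\pm J$. It has no fixed point, so it is antiholomorphic. It is thus induced by an antilinear map $j$ of $\mathbb C^{n/2+1}$, which we may scale so that $j^2=\pm1$. Averaging a Hermitian form under $j$ gives a Fubini–Study metric that descends to $Y$.

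In each case $M_i$ is diffeomorphic to one of the listed spaces for large $i$. This contradiction proves Theorem 2. ∎

## References

[AM] U. Abresch, W. Meyer, *A sphere theorem with a pinching constant below 1/4*, J. Differential Geom. 44 (1996).

[BCW] R. Bamler, E. Cabezas-Rivas, B. Wilking, *The Ricci flow under almost non-negative curvature conditions*, Invent. Math. 217 (2019).

[Be] M. Berger, *Sur les variétés riemanniennes pincées juste au-dessous de 1/4*, Ann. Inst. Fourier 33 (1983).

[Bes] A. Besse, *Einstein Manifolds*, Springer, 1987.

[Br] S. Brendle, *A general convergence result for the Ricci flow in higher dimensions*, Duke Math. J. 145 (2008).

[BS1] S. Brendle, R. Schoen, *Manifolds with 1/4-pinched curvature are space forms*, J. Amer. Math. Soc. 22 (2009).

[BS2] S. Brendle, R. Schoen, *Classification of manifolds with weakly 1/4-pinched curvatures*, Acta Math. 200 (2008).

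[BS3] S. Brendle, R. Schoen, *Sphere theorems in geometry*, arXiv:0904.2604.

[CFG] J. Cheeger, K. Fukaya, M. Gromov, *Nilpotent structures and invariant metrics on collapsed manifolds*, J. Amer. Math. Soc. 5 (1992).

[Ch] B.-L. Chen, *Strong uniqueness of the Ricci flow*, J. Differential Geom. 82 (2009).

[CKL] B. Chow, D. Knopf, P. Lu, *Hamilton's injectivity radius estimate for sequences with almost nonnegative curvature operators*, Comm. Anal. Geom. 10 (2002).

[CMS] D. Cordero-Erausquin, R. McCann, M. Schmuckenschläger, *A Riemannian interpolation inequality à la Borell, Brascamp and Lieb*, Invent. Math. 146 (2001).

[CZ] B.-L. Chen, X.-P. Zhu, *Complete Riemannian manifolds with pointwise pinched curvature*, Invent. Math. 140 (2000).

[DJ] Y. Deng, R. Ji, *Complete Kähler manifolds with pinched Ricci curvature*, arXiv:2610.40419.

[DLSST] A. Deruelle, M.-C. Lee, F. Schulze, M. Simon, P. Topping, *PIC1 pinched manifolds are flat or compact*, arXiv:2603.22086.

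[F] K. Fukaya, *Collapsing Riemannian manifolds to ones with lower dimension II*, J. Math. Soc. Japan 41 (1989).

[FR] F. Fang, X. Rong, *Positive pinching, volume and second Betti number*, Geom. Funct. Anal. 9 (1999).

[GLZ] M. Gao, Y. Liu, G. Zhang, *Curvature sign rigidity and sharp pointwise pinching thresholds*, arXiv:2609.07252.

[Ho] R. Hochard, *Short-time existence of the Ricci flow on complete, non-collapsed 3-manifolds with Ricci curvature bounded from below*, arXiv:1603.08726.

[LN] G. Liu, L. Ni, *Ricci pinching on complete Kähler manifolds*, arXiv:2610.16563.

[LT] M.-C. Lee, P. Topping, *Manifolds with PIC1 pinched curvature*, Geom. Topol. 29 (2025).

[LTa] M.-C. Lee, L.-F. Tam, *Some local maximum principles along Ricci flows*, Canad. J. Math. 74 (2022); arXiv:2005.03189.

[NW] L. Ni, B. Wu, *Complete manifolds with nonnegative curvature operator*, Proc. Amer. Math. Soc. 135 (2007).

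[P1] G. Perelman, *Proof of the soul conjecture of Cheeger and Gromoll*, J. Differential Geom. 40 (1994).

[P2] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[PT1] A. Petrunin, W. Tuschmann, *Asymptotical flatness and cone structure at infinity*, Math. Ann. 321 (2001); arXiv:1607.06257.

[PT2] A. Petrunin, W. Tuschmann, *Diffeomorphism finiteness, positive pinching, and second homotopy*, Geom. Funct. Anal. 9 (1999).

[PTa] P. Petersen, T. Tao, *Classification of almost quarter-pinched manifolds*, Proc. Amer. Math. Soc. 137 (2009).

[Se] D. Serre, *Divergence-free positive symmetric tensors and fluid dynamics*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018).

[ST] M. Simon, P. Topping, *Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces*, Geom. Topol. 25 (2021).

[SY] Y.-T. Siu, S.-T. Yau, *Compact Kähler manifolds of positive bisectional curvature*, Invent. Math. 59 (1980).

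[W] B. Wilking, *A Lie algebraic approach to Ricci flow invariant curvature conditions and Harnack inequalities*, J. Reine Angew. Math. 679 (2013).

[Y] H. Yin, *Ricci pinching on complete Kähler manifolds with nonnegative bisectional curvature*, arXiv:2610.22969.
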